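\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amscd,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\Sq}{\mathrm{Sq}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\pagestyle{plain}
\title{The embedding dimension of simply connected complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for an explicit infinite family of $n$, the least $m$ such that every $r$-connected finite $n$-complex embeds up to homotopy in $\RR^m$. It is $2n-\max\{r,\lceil r\alpha(n)/(r+1)\rceil\}$, where $\alpha(n)$ is the binary digit sum. The proof uses $C_2$-equivariant stable homotopy theory and the homology of infinite loop spaces to show that a power of an Euler class vanishes.
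\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}
Let $\sigma$ be the sign representation of $C_2$ and let $a:S^0\to S^\sigma$ be its Euler class. In Real Johnson-Wilson theory, $a$ is a unit multiple of the nilpotent class $x$ that drives the Bockstein spectral sequence. Kitchloo and Wilson \cite{KW08} used that spectral sequence to prove nonimmersions of projective spaces, and such applications are a stated aim of Lorman's computation for $\mathbb{CP}^\infty$ \cite{Lor16}. A cohomology theory of this kind supplies necessary conditions. Over the sphere spectrum, the vanishing of a suitable multiple of $a^m$ is also sufficient, in the metastable range, for an immersion or embedding in $\RR^m$. In this paper we work over the sphere and obtain both directions for the following problem.

A finite complex \emph{embeds up to homotopy} in $\RR^m$ if it is homotopy equivalent to a compact subpolyhedron of $\RR^m$. Let $e_r(n)$ be the least $m$ for which every $r$-connected finite complex of dimension at most $n$ does so. Stallings \cite{Sta65} and Wall \cite{Wal66} proved that
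$$e_r(n)\le 2n-r .$$
For $r=0$ this is sharp, by the theorem of Bestvina, Kapovich and Kleiner on products of free groups \cite{BKK02}. For $r\ge1$, particular complexes were studied by Cooke \cite{Coo69}. Obstructions just below the Stallings--Wall dimension were found by Connolly and Williams \cite{CW78}, Habegger \cite{Hab84} and Klein \cite{Kle05}. Klein has recently given a complete obstruction in the metastable range \cite{Kle26}. We show that the obstruction often vanishes for all complexes at once, and we find the exact dimension at which this starts.

Write $\alpha(n)$ for the number of ones in the binary expansion of $n$. Fix $r\ge1$ and put
$$s(A)=\max\left\{r,\ \left\lceil \frac{rA}{r+1}\right\rceil\right\}.$$

\begin{thm}\label{thm:main} Let $r\ge1$ and $n\ge\max\{10,2r+4\}$.
\begin{enumerate}
\item[(a)] $e_r(n)\ge 2n-s(\alpha(n))$.
\item[(b)] If $A\ge 1$ is an integer such that $\alpha(n+i)\ge A$ for $0\le i<A/(2r+2)$, then $e_r(n)\le 2n-s(A)$.
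\end{enumerate}
In particular, if $\alpha(n+i)\ge\alpha(n)$ for $0<i<\alpha(n)/(2r+2)$, then
$$e_r(n)=2n-\max\left\{r,\ \left\lceil \frac{r\alpha(n)}{r+1}\right\rceil\right\}.$$
\end{thm}

\begin{remark} The last hypothesis is empty when $\alpha(n)\le 2r+2$. It also holds whenever $2^c$ divides $n$ and $\alpha(n)\le 2^c(2r+2)$. Thus the formula gives $e_r(2^ck)$ for every $k$ and all large $c$. For $r=1$ it reads $e_1(n)=2n-\lceil\alpha(n)/2\rceil$. This applies, for example, when $n\not\equiv3$ mod $4$ and $\alpha(n)\le8$, and when $4\mid n$ and $\alpha(n)\le16$. Taking $A=r+2$ shows that, for every $n$ in the range of the theorem, the Stallings--Wall bound is sharp if and only if $\alpha(n)\le r+1$.
\end{remark}

\begin{remark} Closed $n$-manifolds immerse in $\RR^{2n-\alpha(n)}$ \cite{Coh85} and are conjectured to embed in $\RR^{2n-\alpha(n)+1}$. By (a), the conjectured bound is false for simply connected complexes in every dimension with $\alpha(n)\ge4$. For $r$-connected manifolds the proof of (b) gives smooth embeddings (Corollary \ref{cor:manifold}).
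\end{remark}

\begin{remark} We expect the formula to hold without the hypothesis on $\alpha(n+i)$, but we have not proved this. For $r=1$ the first dimension in our range that remains open is $n=31$, where $e_1(31)$ is $59$ or $60$. Nor do we settle the embedding conjecture for general manifolds.
\end{remark}

Binary digits enter through Brown--Gitler spectra \cite{BG73}, as they do in the immersion theorem. We use them in the form given by Goerss, Lannes and Morel \cite{GLM93}. The idea is to regard the obstruction as a natural transformation, and then to show that there are no natural transformations of the required kind.

Section \ref{sec:2} defines the obstruction and relates it to embeddings, and section \ref{sec:3} proves the lower bound. In section \ref{sec:4} we study the homology of infinite loop spaces as a functor. Section \ref{sec:5} approximates the target of the obstruction by a truncated cobar construction. In sections \ref{sec:6} and \ref{sec:7} we show that the obstruction vanishes and finish the proof. An equivariant lemma on the Tate diagonal is deferred to the appendix.

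\section{The Euler class and embeddings}\label{sec:2}
All categories, functors and limits are understood $\infty$-categorically. A spectrum is \emph{$c$-connective} if its homotopy vanishes below degree $c$, and \emph{$c$-truncated} if its homotopy vanishes above degree $c$. Homology has coefficients in $\FF$.

A genuine $C_2$-spectrum is the same as a triple consisting of a spectrum $Z$ with $C_2$-action, a spectrum $\Phi$ (the geometric fixed points), and a map $\Phi\to Z^{tC_2}$. If $\Phi=0$, its fixed points are $Z_{hC_2}$. The norm $NX$ is the triple formed by $X\wedge X$, $X$ and the Tate diagonal \cite{NS18}. When we apply a Postnikov functor or the Tate construction to a genuine spectrum, we mean its underlying spectrum with action.

For a local system of spectra $E$ on a space $B$, write $X=E_{hB}$ for its colimit. Define genuine spectra $\Delta$ and $Q$ by the cofiber sequence
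$$\Delta=(NE)_{hB}\longrightarrow NX\longrightarrow Q .$$
The first map is an equivalence on geometric fixed points. For $f\in\pi_nX$, let $o_m(f)$ be the equivariant homotopy class of
$$S^n\xrightarrow{\ a^m\ }S^{(m-n)\sigma}\wedge NS^n\xrightarrow{\ Nf\ }S^{(m-n)\sigma}\wedge NX\longrightarrow S^{(m-n)\sigma}\wedge Q .$$
This is natural in $(B,E)$ and is unchanged by suspending $E$ and $f$. It is an Euler class in the sense of Crabb \cite{Cra80}.

The next proposition restates Klein's obstruction theory in the form we need.

\begin{prop}\label{prop:geom} Let $K$ be a simply connected finite complex of dimension at most $n$.
\begin{enumerate}
\item[(a)] If $K$ embeds up to homotopy in $\RR^m$, then $o_m(f)=0$ for all $E$ on $K$ and all $f$.
\item[(b)] Suppose $n\ge3$ and $2m\ge3n+4$. If $o_m(f)=0$ for all $f\in\pi_nE_{hK}$ and all connective $E$ with countable homotopy groups, then $K$ embeds up to homotopy in $\RR^m$.
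\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal D$ be the dualizing local system of $K$, characterized by $\Map(\mathcal D,E)\simeq E_{hK}$. Its fibers are $(-n)$-connective \cite[\S3]{Kle26} and have countable homotopy groups. Put $C=\Sigma^m\mathcal D$ and let $c\in\pi_mC_{hK}$ correspond to the identity. Up to suspension, every $f$ is the image of $c$ under a map of local systems. So we must compare the existence of an embedding with the condition $o_m(c)=0$.

(a) Let $P\simeq K$ be a regular neighborhood in $\RR^m$, and let $T$ be the fiberwise unreduced suspension of $\partial P\to P$. Then $T_{hK}=P/\partial P$. Poincar\'e duality identifies $\Sigma^\infty T$ with $C$ and the collapse map with $c$. Since $c$ is a map of spaces, $a^mNc$ is the composite of $c$ with the diagonal of $P/\partial P$. That diagonal factors through $(T\wedge T)_{hK}$, so $o_m(c)=0$.

(b) We may lift $a^mNc$ to $\pi_m((NC)^{C_2})_{hK}$. The lift corresponds to a section $\gamma$ of the geometric fixed point map $(NC)^{C_2}\to C$. The diagonal identifies $(N-)^{C_2}$ with the quadratic approximation to $\Sigma^\infty\Omega^\infty$. In our range, \cite[Theorem A and \S1.5]{Kle26} says that every such section is, up to homotopy, the diagonal of a desuspension $\Sigma^\infty T\simeq C$ which comes as in (a) from an $m$-dimensional Poincar\'e pair $(P,\partial P)$. Here $P\simeq K$ and $\partial P\to P$ is $(m-n-1)$-connected.

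By the choice of $\gamma$, the class $a^mNc$ is the composite of $c$ with the diagonal of $P/\partial P$. That is, the stable Hopf invariant of $c$ vanishes \cite{CR17}. As $P/\partial P$ is $(m-n-1)$-connected and $m\le3(m-n)-4$, the metastable EHP sequence desuspends $c$ to a map $S^m\to P/\partial P$. This map has degree $\pm1$. For $2m\ge3n+4$, a pair as above which admits such a map has a Poincar\'e embedding in the $m$-disk \cite[\S1]{Kle02}. Both $P$ and $\partial P$ are simply connected and $m\ge6$. Hence the splitting theorem \cite[Theorem 12.1]{Wal70} replaces $P$ by a smooth codimension zero submanifold.
\end{proof}

\section{The lower bound}\label{sec:3}
We prove Theorem \ref{thm:main}(a). As in \cite{BKK02}, the examples come from products. Let $\iota\in H^qK(\ZZ/2,q)$ be the fundamental class, and let $\chi$ be the conjugation of the Steenrod algebra. Under $\iota\mapsto t_1\cdots t_q\in H^*(\RR P^\infty)^{\otimes q}$ we have
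\begin{equation}\label{eq:chi}
\chi(\Sq^{j-q})\iota\longmapsto\sum_{2^{a_1}+\dots+2^{a_q}=j}t_1^{2^{a_1}}\cdots t_q^{2^{a_q}} .
\end{equation}

Suppose first that $\alpha(n)\le r$. Here Thom's classical argument suffices. Take $q=r+1$ and let $K$ be a finite $n$-skeleton of $K(\ZZ/2,q)$. By (\ref{eq:chi}), $\chi(\Sq^{n-q})\iota\ne0$ in $H^n(K)$. If $K$ embeds up to homotopy in $S^m$, then $\Sq^{n-q}$ is nonzero on $H^{m-n-1}$ of the complement. Thus $n-q\le m-n-1$, which says $m\ge2n-r$.

Now let $t=\lfloor\alpha(n)/(r+1)\rfloor\ge1$, so that $s=s(\alpha(n))=\alpha(n)-t$. Divide the binary digits of $n$ into $t$ groups to write $n=n_1+\dots+n_t$ with $q_i=\alpha(n_i)\ge r+1$ and $\sum q_i=\alpha(n)$. Let $B_i=K(\ZZ/2,q_i)$.

The ring $H^*B_i$ is polynomial on primitive generators, one of which is $\iota_i$. So a nonzero homogeneous primitive in the ideal $(\iota_i)$ is a power of $\iota_i$. By (\ref{eq:chi}), the primitive $\chi(\Sq^{n_i-q_i})\iota_i$ is neither zero nor such a power. Hence there is $g_i\in H_{n_i}B_i$ with
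$$\iota_i\cap g_i=0,\qquad\langle\chi(\Sq^{n_i-q_i})\iota_i,g_i\rangle=1 .$$
Define a connective local system on $B_i$ by the fiber sequence
$$E_i\xrightarrow{\ p_i\ }H\FF\xrightarrow{\ \iota_i\ }\Sigma^{q_i}H\FF .$$
Then $g_i$ lifts to $f_i\in\pi_{n_i}(E_i)_{hB_i}$. Let $(B,E,f,p,g,\iota)$ be the external product of these data. Since $E$ is connective, $f$ comes from a finite $n$-skeleton $K$ of $B$, and $K$ is $r$-connected. By Proposition \ref{prop:geom}(a) and naturality, it is enough to show that $o_m(f)\ne0$ for $m<2n-s$.

Let $z$ generate $H^1(BC_2)$. The class $\iota_i\cdot Np_i\in H^{q_i}((\Delta_i)_{hC_2})$ restricts to zero in $H^{q_i}(\Delta_i)$, because $\iota_ip_i=0$. By the Gysin sequence it is divisible by $z$. Taking the product over $i$, we find $v\in H^s(\Delta_{hC_2})$ with $z^tv=\iota\cdot Np$.

Let $\langle v,f\rangle\in\FF$ be the image of $f$ under $X\to\Delta^{tC_2}\to\Sigma^sH\FF^{tC_2}$. The Tate-valued Frobenius $H\FF\to H\FF^{tC_2}$ is the total Steenrod square \cite[Theorem IV.1.15]{NS18}, and $z$ is invertible in the target. The Cartan formula therefore gives
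$$\langle v,f\rangle=\langle\iota\cdot Np,f\rangle=\langle\chi(\Sq^{n-\alpha(n)})\iota,g\rangle=1 .$$
If $o_m(f)=0$, then $f$ is the geometric fixed point class of an element of $\pi_n^{C_2}(S^{(m-n)\sigma}\wedge\Delta)$. Then $\langle v,f\rangle$ comes from
$$\pi_n(S^{(m-n)\sigma}\wedge\Sigma^sH\FF)^{hC_2}=H^{m+s-2n}(BC_2),$$
which forces $m\ge2n-s$. \hfill$\Box$

\section{The homology of infinite loop spaces}\label{sec:4}
From now on, the spaces and spectra on which our functors are defined have countable homotopy groups, so that they form essentially small categories. Let $\mathcal S$ be the category of such $(r+1)$-connective spectra, and write $H(Y)=H_*(\Omega^\infty Y)$. This is a connected bicommutative Hopf algebra. Denote its primitives and indecomposables in degree $i$ by $P_i(Y)$ and $I_i(Y)$. We use three known facts.

\begin{enumerate}
\item[(i)] \cite{Sch70} Such Hopf algebras are equivalent to graded Dieudonn\'e modules $D_*$, with operators $F:D_i\to D_{2i}$ and $V:D_{2i}\to D_i$. The primitives are $\ker V$ and the indecomposables are $\operatorname{coker}F$. In particular $D_k=P_k=I_k$ for $k$ odd. There is a natural splitting $H=\bigotimes_{k\text{ odd}}H^{(k)}$, in which $H^{(k)}$ corresponds to $\bigoplus_a D_{2^ak}$ and is generated in the degrees $2^ak$.
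\item[(ii)] \cite{GLM93} For even $i>0$ there is a natural isomorphism $D_iH(Y)\cong[T(i),Y]$. Here $T(i)$ is the dual Brown--Gitler spectrum. Its cohomology is the Brown--Gitler module $J(i)$, so it is $\alpha(i)$-connective.
\item[(iii)] \cite{Bro63, Cla65} For $1$-connective $Y$, the homology suspension $I_i(Y)\to P_{i+1}(\Sigma Y)$ is injective for $i$ odd and surjective for $i>0$ even. (The general case follows from the finite type case by filtered colimits.)
\end{enumerate}

Say that a functor $M$ from $\mathcal S$ to $\FF$-vector spaces has \emph{weight at least $w$} if $M(\tau_{\ge w}Y)\to M(Y)$ is always an isomorphism. By (ii), $D_iH$ has weight at least $\alpha(i)$ for even $i$. Odd degrees need more care.

\begin{lemma}\label{lemma:odd} Let $k$ be odd. Then $P_k(\tau_{\ge\alpha(k)}Y)\to P_k(Y)$ is onto, and its kernel $L_k(Y)$ has weight at least $\alpha(k+1)$.
\end{lemma}
\begin{proof}
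As $P_1=0$ on $\mathcal S$, assume $k\ge3$. Facts (i)--(iii) give natural maps
$$[\Sigma T(k-1),Y]\twoheadrightarrow P_k(Y)\hookrightarrow[T(k+1),\Sigma Y].$$
The spectrum $\Sigma T(k-1)$ is $\alpha(k)$-connective, which proves the first claim. Let $w=\alpha(k+1)\le\alpha(k)$. Since $[T(k+1),\tau_{<w}Y]=0$, the map $[T(k+1),\Sigma\tau_{\ge w}Y]\to[T(k+1),\Sigma Y]$ is injective. So $P_k(\tau_{\ge w}Y)\to P_k(Y)$ is injective as well as surjective. Hence $P_k$ has weight at least $w$, and so does $L_k$.
\end{proof}

Call a functor from $\mathcal S$ to the derived category of $\FF$ \emph{negligible} if it lies in the thick subcategory generated by the functors $M_1\otimes M_2$ with $M_1(0)=M_2(0)=0$.

\begin{prop}\label{prop:cells} For $j\ge1$, the functor $\Sigma^jH_j$ has a finite filtration in which each quotient is either negligible or of the form $\Sigma^{j'}M$, where $j'\ge j$ and $M$ has weight at least $\alpha(j')$.
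\end{prop}
\begin{proof}
By (i), $H_j$ is a sum of tensor products of functors $H^{(k)}_{kb}$. Summands with two or more factors of positive degree are negligible. Consider a single factor $H^{(k)}_{kb}$ with $kb=j$, and let $b=\sum_i2^{b_i}$ be the binary expansion. The coproduct and product give
$$H^{(k)}_{kb}\longrightarrow\bigotimes_iH^{(k)}_{k2^{b_i}}\longrightarrow H^{(k)}_{kb}.$$
Filter by powers of the augmentation ideal. The associated graded is spanned by products of primitives whose degrees have the form $2^ak$. The composite multiplies such a product by the coefficient of $\prod y_i^{2^{b_i}}$ in $(\sum y_i)^b$, which is odd. So the composite is an isomorphism, and $H^{(k)}_{kb}$ is negligible unless $b$ is a power of $2$.

Suppose that $b$ is a power of $2$. By (ii) and Lemma \ref{lemma:odd}, the map $H^{(k)}(\tau_{\ge\alpha(k)}Y)\to H^{(k)}(Y)$ is onto. Its Hopf kernel is the exterior algebra on $L_k(Y)$. In degree $j$ we obtain an exact sequence
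$$0\longrightarrow R\longrightarrow H^{(k)}_j\circ\tau_{\ge\alpha(k)}\longrightarrow H^{(k)}_j\longrightarrow0 .$$
The middle term has weight at least $\alpha(k)=\alpha(j)$, so it remains to treat $\Sigma^{j+1}R$. A connected Hopf algebra is free over a Hopf subalgebra. Thus powers of the ideal generated by $L_k$ filter $R$ with quotients $\Lambda^iL_k\otimes H^{(k)}_{j-ki}$, for $1\le i\le b$. These are negligible for $i<b$. In the exact Koszul complex
$$0\to\Gamma^bL_k\to\Gamma^{b-1}L_k\otimes\Lambda^1L_k\to\dots\to\Gamma^1L_k\otimes\Lambda^{b-1}L_k\to\Lambda^bL_k\to0$$
the inner terms are negligible. The only remaining quotient is therefore $\Sigma^{j+b}\Gamma^bL_k$. Finally, $\Gamma^bL_k$ has weight at least $\alpha(k+1)=\alpha(j+b)$.
\end{proof}

Write $\Nat(M,G)$ for the spectrum of natural transformations between functors to spectra. We record three formal properties. Each remains true when the functors depend on further variables.
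\begin{enumerate}
\item[(N1)] If $U$ has a right adjoint $U'$, then $\Nat(M,G\circ U)\simeq\Nat(M\circ U',G)$.
\item[(N2)] If $M$ has weight at least $w$, then $\Nat(M,G)$ may be computed on the subcategory of $w$-connective spectra. This is (N1) for the inclusion of that subcategory.
\item[(N3)] If $G$ preserves finite sums and $M$ is negligible or constant, then $\Nat(M,G)=0$.
\end{enumerate}
Property (N3) is Pirashvili's vanishing lemma; see \cite{FLS94}, where it is also combined with the Koszul complex. To recall the proof, (N1) gives $\Nat(M_1\otimes M_2,G)=\Nat(M_1(Y)\otimes M_2(Y'),G(Y)\vee G(Y'))$. Each summand of the target is independent of one variable. That variable may then be set to zero in the source, which makes the source vanish. For constant $M$ we have $\Nat(M,G)=\Map(M,G(0))=0$.

\section{The truncated cobar construction}\label{sec:5}
Let $\mathcal C$ be the category of pairs $(B,E)$, where $B$ is a pointed $r$-connected space and $E$ is a connective local system on $B$. A morphism consists of a pointed map $g:B\to B'$ and a map $E\to g^*E'$. The functor
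\begin{equation}\label{eq:U}
U(B,E)=(\Sigma^\infty B,\ E_{hB})
\end{equation}
has a right adjoint, which sends $(Y,X)$ to $\Omega^\infty Y$ with the constant system $X$.

Let $E\to E^\bullet$ be the cosimplicial resolution for the monad that sends $E$ to the constant system $X=E_{hB}$. Thus $E^k$ is constant with fiber $B^k_+\wedge X$, and each codegeneracy omits a factor of $B$. The multiplication of the monad maps $E^\bullet$ to the constant cosimplicial object $X$. We get maps of cosimplicial spectra with $C_2$-action
$$\Delta\longrightarrow\Delta^\bullet\longrightarrow NX,\qquad\Delta^k=(NE^k)_{hB}=B_+\wedge N(B^k_+\wedge X).$$
The base point gives a section of $\Delta^k\to NX$ for each $k$.

\begin{lemma}\label{lemma:cobar} For $A\ge1$, the total fiber of the square
$$\begin{CD}\Delta@>>>NX\\@VVV@VVV\\ \Tot\tau_{<A}\Delta^\bullet@>>>\tau_{<A}NX\end{CD}$$
is $s(A)$-connective. The totalization is finite.
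\end{lemma}
\begin{proof}
We may forget the action. The fiber of the diagonal of $B$ over $(x,y)$ is the space $P_{x,y}$ of paths from $x$ to $y$. So $\Delta$ is the colimit over $B\times B$ of $\Sigma^\infty_+P_{x,y}\wedge E_x\wedge E_y$. The space $P_{x,y}$ is the totalization of the geometric cobar construction $B^\bullet$. Since $B$ is simply connected, the Tot tower of $\Sigma^\infty_+B^\bullet$ converges to $\Sigma^\infty_+P_{x,y}$ with connectivity tending to infinity. Hence
$$\Delta\simeq\Tot\Omega^\bullet,\qquad\Omega^l=X\wedge B^l_+\wedge X .$$
The normalization of $\Omega^l$ is $X\wedge B^{\wedge l}\wedge X$, which is $l(r+1)$-connective. Cutting a path at its midpoint identifies $\Delta^\bullet$ with the edgewise subdivision $\Omega^{2\bullet+1}$. Subdivision does not change totalizations. Also, normalized terms are summands, so they commute with Postnikov functors.

It follows that the total fiber is the limit of a tower with layers
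$$\Sigma^{-l}\tau_{\ge A}(X\wedge B^{\wedge l}\wedge X),\qquad l\ge1 .$$
The $l$th layer is $\max\{A-l,lr\}$-connective. This integer is at least $r$. It is also at least the weighted mean $(r(A-l)+lr)/(r+1)=rA/(r+1)$, and it tends to infinity with $l$. This proves the first claim. The second holds because the normalization of $\Delta^k$ is $k(r+1)$-connective.
\end{proof}

\section{Vanishing in the Tate construction}\label{sec:6}
Fix $A\ge1$ and $n$, put $d=\lfloor(A-1)/(2r+2)\rfloor$, and assume
\begin{equation}\label{eq:hyp}
n\ge2A-1,\qquad\alpha(n+i)\ge A\quad\text{for }0\le i\le d .
\end{equation}
Proposition \ref{prop:tower} in the appendix provides a tower of functors $F_u$, with $F_0=\mathrm{id}$, and lifts $F_uX\to(\tau_{\ge u}NX)^{tC_2}$ of the Tate diagonal. For $0\le u\le A$ define the following functors on $\mathcal C$:
$$X_u=(F_uE/F_AE)_{hB},\qquad Z_u^k=\tau_{<A}\big((\tau_{\ge u}NE^k)_{hB}\big),\qquad Z'_u=\tau_{<A}\tau_{\ge u}NX .$$
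Since $Z_A^k$ and $Z'_A$ vanish, the maps $E\to E^\bullet\to X$ give a natural square of towers
\begin{equation}\label{eq:square}
\begin{CD}X_u@>>>F_uX/F_AX\\@VVV@VVV\\ \Tot\,(Z_u^\bullet)^{tC_2}@>>>(Z'_u)^{tC_2}.\end{CD}
\end{equation}
Let $G_u^k$ be the fiber of $(Z_u^k)^{tC_2}\to(Z'_u)^{tC_2}$.

Next we isolate the part of $X_*$ near degree $n$. A connective cover in the Beilinson $t$-structure gives a natural map of towers $W_*\to X_*$ with $W_A=0$ and
$$\gr_uW=\tau_{\ge n-u}\gr_uX_* .$$
The cofiber of $W_0\to X_0$ is $(n-1)$-truncated, so $\pi_nW_0\to\pi_nX_0$ is onto. Each $W_u$ is $(n-A+1)$-connective, hence $A$-connective, whereas $F_uX/F_AX$ is $(A-1)$-truncated. The composite $W_*\to F_*X/F_AX$ therefore has an essentially unique nullhomotopy. With (\ref{eq:square}), this defines a natural map of towers
$$\omega:W_*\longrightarrow\Tot G_*^\bullet .$$

\begin{prop}\label{prop:vanish} The map $\omega:W_0\to\Tot G^\bullet_0$ is zero on $\pi_n$.
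\end{prop}
\begin{proof}
We first describe the target. Let $Y=\Sigma^\infty B$, so that $B^k_+\wedge X=\bigvee_SY^{\wedge S}\wedge X$, where $S$ runs over the subsets of $\{1,\dots,k\}$. The norm of a wedge is the wedge of the norms together with induced summands. Postnikov functors preserve induced spectra, and the Tate construction kills them. Hence
\begin{equation}\label{eq:split}
G_u^k\simeq\bigvee_{(\epsilon,S)\ne(0,\emptyset)}\Big(\tau_{<A}\big(Y^{\wedge\epsilon}\wedge\tau_{\ge u}N(Y^{\wedge S}\wedge X)\big)\Big)^{tC_2},\qquad\epsilon\in\{0,1\}.
\end{equation}
The normalization consists of the summands with $S=\{1,\dots,k\}$. These vanish when $2k(r+1)\ge A$, that is, when $k>d$. Consequently the fiber of $\Tot G_0^\bullet\to\Tot\tau_{\le n+d}G_0^\bullet$ is $(n+1)$-connective.

It now suffices to show that every natural map of towers $W_*\to\Tot\tau_{\le n+d}G^\bullet_*$ is null. The spectrum of such maps is built by extensions and limits from the spectra $\Nat(\gr_uW,\tau_{\le n+d}G_u^k)$. We will show that each of these is $(-1)$-truncated.

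Since $B$ is simply connected, the local systems $\pi_tE$ are constant. By Proposition \ref{prop:tower}, the Postnikov layers of $\gr_uW$ are finite sums of functors
$$\Sigma^{j+t'}H_j(B)\otimes V,\qquad j+t'\ge n-u .$$
Here $V$ is an $\FF$-vector space depending only on the group $\pi_tE$, and $t'\in\{t,t+1\}$. If $u=0$, then $t=t'=0$. Only the finitely many layers in degrees at most $n+d$ matter.

By (\ref{eq:split}), each $G_u^k$ factors through the functor $U$ of (\ref{eq:U}). By (N1), we may therefore take $B=\Omega^\infty Y$ and $E=X$ in the source, and work with functors of $(Y,X)$. A summand of (\ref{eq:split}) is the restriction to the diagonal of
$$G=\Big(\tau_{<A}\big(Y_0\wedge\tau_{\ge u}N(\textstyle\bigwedge_{i\in S}Y_i\wedge X)\big)\Big)^{tC_2},$$
where $Y_0$ is omitted if $\epsilon=0$. Both $G$ and $\tau_{\le n+d}G$ preserve finite sums in each $Y_i$. Apply (N1) to the diagonal and use the K\"unneth formula. The source becomes a sum of functors
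$$\Sigma^{t'}V\otimes\bigotimes_i\Sigma^{j_i}H_{j_i}(Y_i),\qquad\sum j_i=j .$$
By (N3) we may assume that every $j_i$ is positive. By Proposition \ref{prop:cells} and (N3), we may then replace the $i$th factor by $\Sigma^{j'_i}M_i$, where $j'_i\ge j_i$ and $M_i$ has weight at least $w_i=\alpha(j'_i)$. By (N2), we may restrict to $w_i$-connective $Y_i$ and to $t$-connective $X$.

Let $j'=\sum j'_i$. If $j'>n+d$, the source lies above the top degree of the target and we are done. Suppose $j'\le n+d$. We claim that $G$ vanishes on the subcategory to which we have restricted. Put $\beta=\alpha(n-j')$ if $j'<n$, and $\beta=0$ otherwise. By (\ref{eq:hyp}) and the subadditivity of $\alpha$,
$$\sum w_i\ge\alpha(j')\ge A-\beta .$$
Let $w=\sum_{i\in S}w_i$. It is enough to show that $\tau_{\ge u}N(\bigwedge_SY_i\wedge X)$ is $(w+\beta)$-connective, for then the spectrum inside $\tau_{<A}$ is $A$-connective.

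That cover is $u$-connective and $(2w+2t)$-connective. It is also $4$-connective if $S\ne\emptyset$. So we are done if $\beta\le w+2t$. Otherwise $w+2t\le\beta-1$. In that case $j'<n$, which forces $u\ge1$, and
$$2^\beta-1\le n-j'\le u+t+1 .$$
If $\beta=1$, then $w=0$ and $u\ge1$ suffices. If $\beta=2$, then $t=0$ and $u\ge2$. Either $w=0$, or else $w=1$ and $S\ne\emptyset$, and both cases are covered. If $\beta\ge3$, then
$$u\ge2^\beta-2-t\ge2\beta-1-t\ge w+\beta .$$
This proves the claim and the proposition.
\end{proof}

\section{The upper bound}\label{sec:7}

\begin{thm}\label{thm:euler} Assume (\ref{eq:hyp}). Then $o_m(f)=0$ for all $(B,E)\in\mathcal C$, all $f\in\pi_nE_{hB}$ and all $m\ge2n-s(A)$.
\end{thm}
\begin{proof}
Write $Z=\Tot\tau_{<A}\Delta^\bullet$ and $Z'=\tau_{<A}NX$. The totalization is finite, so $\Tot G_0^\bullet$ is the fiber of $Z^{tC_2}\to Z'^{\,tC_2}$. Consider
$$S^n\xrightarrow{\ f\ }X\longrightarrow\Delta^{tC_2}\longrightarrow Z^{tC_2}\longrightarrow Z'^{\,tC_2}.$$
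The full composite factors through $X/F_AX$, where $f$ has an essentially unique nullhomotopy. Let $h'$ be the resulting nullhomotopy in $Z'^{\,tC_2}$. Lift the image of $f$ in $\pi_nX_0$ to $\pi_nW_0$. Then $\omega$ sends this lift to the pair formed by $S^n\to Z^{tC_2}$ and $h'$. By Proposition \ref{prop:vanish}, the map $S^n\to Z^{tC_2}$ has a nullhomotopy $h$ that lifts $h'$.

Let $C$ and $C'$ be the fibers of $\Delta\to Z$ and $NX\to Z'$. The nullhomotopies give compatible maps $S^n\to C^{tC_2}\to C'^{\,tC_2}$. These define genuine spectra $\mathbf C$ and $\mathbf C'$ with geometric fixed points $S^n$, and a commutative square
$$\begin{CD}\mathbf C@>>>\mathbf C'\\@VVV@VVV\\ \Delta@>>>NX.\end{CD}$$

The map $Nf:NS^n\to NX$ lifts to $\mathbf C'$. Indeed, its underlying map lifts uniquely to $C'$, and we need only check that the induced nullhomotopy in $Z'^{\,tC_2}$ is $h'$. This follows from the naturality of $X/F_AX\to(\tau_{<A}NX)^{tC_2}$ with respect to $f$, since both $S^n/F_AS^n$ and $\tau_{<A}NS^n$ vanish.

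Thus $o_m(f)$ comes from $\pi_n^{C_2}(S^{(m-n)\sigma}\wedge\mathbf C'/\mathbf C)$. The spectrum $\mathbf C'/\mathbf C$ has trivial geometric fixed points, so this group is $\pi_n(S^{(m-n)\sigma}\wedge C'/C)_{hC_2}$. By Lemma \ref{lemma:cobar}, $C'/C$ is $(s(A)+1)$-connective. The group vanishes because $m-n+s(A)+1>n$.
\end{proof}

\emph{Proof of Theorem \ref{thm:main}.} Part (a) was proved in section \ref{sec:3}. For (b), note that $n\ge10$ implies $n\ge2\alpha(n)+4$, and that $A\le\alpha(n)$. So (\ref{eq:hyp}) holds. Together with $n\ge2r+4$, this also gives $n\ge2s(A)+4$, which means that $m=2n-s(A)$ satisfies $2m\ge3n+4$. Now combine Theorem \ref{thm:euler} with Proposition \ref{prop:geom}(b). \hfill$\Box$

\begin{cor}\label{cor:manifold} Under the hypotheses of Theorem \ref{thm:main}(b), every closed smooth $r$-connected $n$-manifold $M$ embeds smoothly in $\RR^{2n-s(A)}$. In particular, for $n\ge\max\{10,2r+4\}$ and $\alpha(n)\le2r+1$, it embeds in $\RR^{2n-\alpha(n)+1}$.
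\end{cor}
\begin{proof}
Take $E=S^{n-TM}$, let $f$ be the Pontryagin--Thom class, and put $m=2n-s(A)$. Let $F\subset M\times M$ be the complement of the diagonal. Equivariant Atiyah duality identifies $Q$ with the $n(1+\sigma)$-fold suspension of the dual of $F_+$. It identifies $o_m(f)$ with the stable cohomotopy Euler class of $m\sigma$ over $F$. Since $2n\le2m-3$, the vanishing of this class gives an equivariant map $F\to S(m\sigma)$ \cite{Cra80}. Since $2m\ge3n+3$, Haefliger's theorem \cite{Hae62} then gives a smooth embedding. For the last statement take $A=\alpha(n)$.
\end{proof}

\section{Appendix}
Here we lift the Tate diagonal through the Whitehead tower of $NX$. We use two mechanisms familiar from root invariants \cite{Jon85}: the norm doubles connectivity, and the equivariant Hopf map lifts the integer $2$. For an abelian group $\pi$, let $H\pi/2$ denote the cofiber of $2$ on $H\pi$. It is naturally an $H\FF$-module, with homotopy in degrees $0$ and $1$.

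\begin{prop}\label{prop:tower} There is a tower $\cdots\to F_1\to F_0=\mathrm{id}$ of endofunctors of connective spectra, with a natural map of towers $F_uX\to(\tau_{\ge u}NX)^{tC_2}$ that extends the Tate diagonal, such that
$$F_0X/F_1X=H(\pi_0X\otimes\FF),\qquad F_uX/F_{u+1}X=\bigvee_{t=0}^{u-1}\Sigma^tH\pi'_t/2\quad(u\ge1).$$
Here $\pi'_0=2\pi_0X$ and $\pi'_t=\pi_tX$ for $t>0$.
\end{prop}
\begin{proof}
Let $\pi=\pi_0X$ and let $F_1X$ be the fiber of $X\to H(\pi\otimes\FF)$, so that $\pi_tF_1X=\pi'_t$. By naturality of the Tate diagonal, the composite $F_1X\to(NX)^{tC_2}\to H(\pi\otimes\pi)^{tC_2}$ factors through the map induced by $i:2\pi\otimes2\pi\to\pi\otimes\pi$. The formula $g(2x\otimes2y)=2(x\otimes y)$ gives a well-defined natural equivariant homomorphism with $i=2g$. Hence $i$ factors naturally through the induced module $\ZZ[C_2]\otimes\pi\otimes\pi$, whose Tate construction vanishes. This provides a natural lift $F_1X\to(\tau_{\ge1}NX)^{tC_2}$. In other words, we have a genuine spectrum $N_1X$ over $NX$, with underlying spectrum $\tau_{\ge1}NX$ and geometric fixed points $F_1X$.

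The Hopf map $\mathbb C^2\setminus0\to\mathbb{CP}^1$ commutes with conjugation. It stabilizes to $\eta:S^\sigma\to S^0$, which has degree $\pm2$ on geometric fixed points. For $u\ge1$ let
$$N_uX=\colim_{t,l\ge0,\ t+l\ge u-1}S^{l\sigma}\wedge N_1(\tau_{\ge t}X).$$
This is the Day convolution of the tower of powers of $\eta$ with the tower $N_1(\tau_{\ge t}X)$. Each term has underlying connectivity at least $l+\max\{1,2t\}\ge u$. The underlying tower of $N_*X$ therefore maps uniquely, over $NX$, to the Whitehead tower. Let $F_uX$ be the geometric fixed points of $N_uX$. The required maps are
$$F_uX\longrightarrow(N_uX)^{tC_2}\longrightarrow(\tau_{\ge u}NX)^{tC_2}.$$
Geometric fixed points preserve colimits and smash products. So $F_{*+1}X$ is the Day convolution of the Whitehead tower of $F_1X$ with the tower of powers of $\pm2$ on the sphere. Its associated graded is the smash product of the two associated gradeds, which is the stated wedge.
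\end{proof}

\end{document}
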